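# Conformal maps between Julia sets are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f,g$ be rational maps whose Julia sets are not the sphere, a circle or a circular arc. We prove that every local holomorphic map carrying $J_g$ to $J_f$ is a branch of an algebraic correspondence that is preperiodic under a pair of iterates of $g$ and $f$. No expansion, local connectivity or measure hypothesis is needed. This answers the question of Dujardin–Favre–Gauthier for all non-smooth Julia sets. It also settles the classical problem of rational maps with the same non-smooth Julia set: such maps have the same measure of maximal entropy.

## 1. Introduction

All rational maps have degree at least $2$. We write $J_f$ for the Julia set of $f$ and $\mu_f$ for its measure of maximal entropy. The set $J_f$ is *smooth* if it is $\hat{\mathbb C}$, a circle or an arc of a circle. A *symmetry from $J_g$ to $J_f$* is a non-constant holomorphic map $h:U\to\hat{\mathbb C}$, on a connected open set meeting $J_g$, such that
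$$h^{-1}(J_f)=U\cap J_g .$$
When $f=g$ we call it a symmetry of $J_f$. By a theorem of Fatou, smoothness is a local property (see [DFG, §2.2]). So if a symmetry exists, both Julia sets are smooth or neither is. Unrelated maps can share a smooth Julia set, so rigidity can hold only in the non-smooth case.

### Previous results

The problem of deciding when $J_f=J_g$ goes back to Julia and Fatou. For polynomials it was solved in [BE, Bea, SS]. For rational maps, Levin and Przytycki [LP] characterized the equality $\mu_f=\mu_g$ by a functional equation. They showed that a common non-smooth Julia set forces this equation *provided there are no parabolic basins, Siegel discs or Herman rings*. The general case was still listed as open in October 2026 [Du].

Dujardin, Favre and Gauthier [DFG] asked more generally whether every symmetry between non-smooth Julia sets comes from an algebraic correspondence; see also [JX, Question 1.1]. This was known in the following cases.

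- For polynomials, when one of them is topologically Collet–Eckmann [DFG], or has a Julia set that is disconnected or locally connected (Ji and Xie [JX], extending [Luo, DFG]).
- When $h$ identifies the measure classes of two non-atomic ergodic invariant measures with positive Lyapunov exponents ([JX], extending [DFG]).
- When the non-conical points of one of the maps form a set of Hausdorff dimension zero [JX].

### New results

We remove all of these hypotheses.

**Theorem A.** *Let $f,g$ be rational maps with $J_g$ not smooth, and let $h:U\to\hat{\mathbb C}$ be a symmetry from $J_g$ to $J_f$.*

1. *The graph of $h$ lies in an irreducible algebraic curve that is preperiodic under $(g^a,f^b)$, for some $a,b\ge1$ with $(\deg g)^a=(\deg f)^b$.*
2. *We have $h^*\mu_f=c\,\mu_g$ on $U$ for a rational number $c>0$.*
3. *There are finitely many algebraic curves, depending only on $f$ and $g$, such that some $(g^n,f^m)$ maps the graph of $h$ into one of them.*

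**Theorem B.** *Let $f,g$ be rational maps with $J_g$ not smooth. The following are equivalent.*

- (a) $J_f=J_g$.
- (b) $J_f\cap U=J_g\cap U\ne\emptyset$ *for some open set $U$.*
- (c) $\mu_f=\mu_g$.
- (d) *Some iterates $F$ of $f$ and $G$ of $g$ satisfy $F\circ F=F\circ G$ and $G\circ F=G\circ G$.*

The new implications are those from (a) and (b) to (c).

**Corollary C.** *No conformal map carries a non-empty relatively open subset of a non-smooth Julia set onto a relatively open subset of the limit set of a non-elementary Kleinian group.*

We do not treat the measure version of the problem for smooth Julia sets, or the real-analytic and $C^1$ variants in [JX].

### Method

Earlier proofs find a point and a sequence of scales at which both maps expand. The difficulty is that one map might expand only where the other does not.

We use the Fatou set instead. Sullivan's theorem reduces Theorem A to symmetries of a single Julia set that preserve a periodic Fatou component near a boundary point. Such a symmetry is $C^{1+\theta}$ on a very thick subset of the ideal boundary, however wild the true boundary is (§4). For a basin, this produces a point where both expansions occur (§5). For a rotation domain, a counting argument shows that the symmetry must be a rotation, and rotations are algebraic (§6).

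## 2. Quoted results

We use the basic theory of iteration freely [CG]. Every Fatou component is preperiodic, and there are finitely many periodic components. Each periodic component is simply connected, infinitely connected, or a Herman ring. The measure $\mu_f$ has support $J_f$ and continuous potentials, and $f^*\mu_f=(\deg f)\mu_f$. We need three further results.

**(L)** (Levin [Le, Theorem 1]; see [DFG, §2.2].) *If $J_f$ is not smooth, a normal family of symmetries of $J_f$ on a common domain, all of whose limits are non-constant, is finite.*

Precomposing with a local inverse of one member gives the same statement for symmetries from $J_g$ to $J_f$. In particular, a sequence of symmetries with a non-constant limit is eventually constant.

**(N)** ([DFG, §2.3].) *Let $\nu\neq0$ be a measure on a domain $D$. Suppose $F_k:D\to\hat{\mathbb C}$ are holomorphic and $F_k^*\mu_f=c_k\nu$, with $c_k$ in a compact subset of $(0,\infty)$. Then $(F_k)$ is normal and its limits are non-constant.*

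**(A)** (Ahlfors' five islands theorem; see [Ber].) *Let $D_1,\dots,D_5$ be Jordan domains with disjoint closures, and let $V$ be an open set meeting $J_g$. Then some inverse branch of some $g^n$, $n\ge1$, maps some $D_i$ into $V$.*

From now on $J_f$ and $J_g$ are not smooth and, after conjugation, do not contain $\infty$. Diameters of sets are spherical, and discs $B(w,r)$ are Euclidean.

## 3. Criteria for algebraicity

Let $\mathcal X$ be the set of irreducible germs of analytic curves in $\hat{\mathbb C}\times\hat{\mathbb C}$ that are neither horizontal nor vertical. Puiseux parametrizations make $\mathcal X$ a disjoint union of Riemann surfaces. This is the classical construction of complete analytic functions, with algebraic branch points included. Let $\pi=(\pi_1,\pi_2)$ be the base point map.

Any pair of non-constant meromorphic functions on a connected Riemann surface lifts to a holomorphic map into $\mathcal X$. The compact components of $\mathcal X$ are the normalizations of irreducible algebraic curves. The map $(g^n,f^m)$ induces a holomorphic map $G_{n,m}:\mathcal X\to\mathcal X$ with finite fibres, and these maps commute.

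Call a component *dynamical* if some $G_{n,m}$ maps it into a compact component that is invariant under some $G_{a,b}$ with $a,b\ge1$. By commutativity, a component is dynamical if and only if the component containing its image under a given $G_{n,m}$ is dynamical.

A symmetry is *dynamical* if the component containing its graph is. This property is unchanged by restriction, by inversion, and by composition with iterates or their inverse branches.

**Lemma 3.1.** *Let $X$ be dynamical, with $a,b$ as above. Then $X$ is compact, $\pi(X)$ is preperiodic under $(g^a,f^b)$, and $(\deg g)^a=(\deg f)^b$. Moreover $\pi_2^*\mu_f=c\,\pi_1^*\mu_g$ on $X$ for a rational $c>0$.*

*Proof.* Let $X'\supset G_{n,m}(X)$ be the compact invariant component. The set $\pi(X)$ lies in the preimage of an algebraic curve, so $X$ is compact. For large $l$, the component $G_{la,lb}(X)=G_{la-n,lb-m}(X')$ is invariant under $G=G_{a,b}$. This gives preperiodicity.

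On $X'$ we have $\pi_1G=g^a\pi_1$ and $\pi_2G=f^b\pi_2$. Hence $G|_{X'}$ has degree $d=(\deg g)^a=(\deg f)^b$. The probability measures $\pi_1^*\mu_g/\deg\pi_1$ and $\pi_2^*\mu_f/\deg\pi_2$ on $X'$ are both multiplied by $d$ under $G^*$. Their difference is $dd^cu$ with $u$ continuous, so $u\circ G-d\,u$ is constant. Comparing oscillations shows that $u$ is constant, so the two measures agree. Now pull back by $G_{n,m}$. ∎

The next lemma adapts the continuation argument of Buff–Epstein [BuE] and Inou [In]; compare [JX, §2]. It needs no repelling fixed point, which will matter for rotation domains.

**Lemma 3.2.** *Let $X$ be a component such that $\pi_1(X)$ meets $J_g$. Suppose the maps $G_k=G_{n_k,m_k}$ send $X$ into itself, where $n_k,m_k\ge1$ and $n_k\to\infty$. Suppose there is $\xi\in X$ such that $\pi_1(\xi)$ is not periodic and $\{G_k(\xi)\}$ is relatively compact in $X$. Then $X$ is compact, hence dynamical.*

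*Proof.* No subsequence of $(g^n)$ is normal near a point of $J_g$. Hence no subsequence of $(G_k)$ converges to a holomorphic map $X\to X$, and $X$ is not hyperbolic. Suppose $X$ is not compact. Then $X$ is $\mathbb C$ or $\mathbb C^*$. Since their fibres are finite, the $G_k$ are polynomials or monomials respectively.

Suppose infinitely many $G_k$ are automorphisms. On $\mathbb C^*$ they would have a convergent subsequence. On $\mathbb C$ they would be commuting affine maps with multipliers tending to $\infty$, so they would share a fixed point. Since $G_k(\xi)$ is bounded, this point would be $\xi$, and $\pi_1(\xi)$ would be periodic.

So some $G=G_k^2$ has degree $d\ge2$, and each puncture of $X$ is a superattracting fixed point of $G$. The set $E=\pi_1^{-1}(J_g)$ is completely invariant under $G$. In a Böttcher disc at a puncture, it is therefore invariant under multiplication by all $d^j$-th roots of unity.

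If $\pi_1$ had an essential singularity at the puncture, Picard's theorem would give a point of $E$ in this disc, which we may take non-critical for $\pi_1$. The rotations would then give non-trivial symmetries of $J_g$ converging to the identity, contrary to (L). Thus $\pi_1$ extends over the puncture, and so does $\pi_2$ by the same argument. Lifting to $\mathcal X$, the identity map $X\to X$ extends continuously over a puncture. This is absurd. ∎

In the rest of this section, $h:U\to\hat{\mathbb C}$ is a univalent symmetry from $J_g$ to $J_f$. The following is a version of the bi-conical criterion of [JX], which originates in [LP].

**Lemma 3.3.** *Let $p\in U\cap J_g$ be a point that is not preperiodic, and let $r_k\to0$. Suppose that*
$$u_k(\zeta)=g^{n_k}(p+r_k\zeta),\qquad v_k(\zeta)=f^{m_k}h(p+r_k\zeta)$$
*converge on the unit disc to non-constant maps $u,v$. Then $h$ is dynamical.*

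*Proof.* We may assume that $n_k$ and $m_k$ increase strictly. Let $\xi_\infty\in\mathcal X$ be the germ parametrized by $(u,v)$ at $0$. Represent it by a closed curve $Y$ in a small open set $P$, with $Y$ homeomorphic under $\pi$ to a coordinate disc around $\xi_\infty$. After shrinking the $\zeta$-disc, $(u,v)$ maps it into $Y$, and $(u_k,v_k)$ maps it into $P$ for large $k$.

Since $u(0)\in J_g$ and $J_g$ is perfect, the disc contains a point $\zeta_0$ with $u(\zeta_0)\in J_g$ at which $u$ is locally injective. Near $u(\zeta_0)$, the symmetries $v_ku_k^{-1}$ converge to $vu^{-1}$. By (L) they equal it for large $k$. By the identity theorem, $(u_k,v_k)$ then maps the whole disc into $Y$.

So the germs $\xi_k$ parametrized by $(u_k,v_k)$ at $0$ converge to $\xi_\infty$ in $\mathcal X$. Fix a large $l$. Apply Lemma 3.2 to the point $\xi_l$ and the maps $G_{n_k-n_l,\,m_k-m_l}$, which send $\xi_l$ to $\xi_k$. ∎

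Call $p\in J_g$ *fast* for $g$ if there are $C,\varepsilon>0$ such that, for every $k\ge1$, some $n\le Ck$ satisfies $\operatorname{diam}g^n(B(p,2^{-k}))\ge\varepsilon$.

**Lemma 3.4.** *If $p\in U\cap J_g$ is fast for $g$ and not preperiodic, and $h(p)$ is fast for $f$, then $h$ is dynamical.*

*Proof.* Let $L$ be a spherical Lipschitz constant for $f$ and $g$, take $\varepsilon$ small, and put $B_k=B(p,2^{-k})$. Let $n_k$ and $m_k$ be the first times at which $g^n(B_k)$ and $f^mh(B_k)$ have diameter at least $\varepsilon$. These diameters are then at most $L\varepsilon$. So the maps $u_k,v_k$ of Lemma 3.3, with $r_k=2^{-k}$, form normal families.

The sequences $n_k,m_k$ are non-decreasing and $O(k)$. Hence there is $C$ such that $n_{k+1}-n_k\le C$ and $m_{k+1}-m_k\le C$ hold simultaneously for infinitely many $k$. For these $k$, the images of $\{|\zeta|<1/2\}$ under $u_k$ and $v_k$ have diameter at least $\varepsilon L^{-C}$. The limits are therefore non-constant. ∎

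**Lemma 3.5.** *Let $D_1,\dots,D_5$ be Jordan domains with disjoint closures, each meeting $J_g$. For one of them, $D$, there are inverse branches $\Gamma_k:D\to U$ of iterates of $g$, with $\operatorname{diam}\Gamma_k(D)\to0$, having the following property. If, for some $m_k\ge0$, a subsequence of $f^{m_k}h\Gamma_k$ converges on $D$ to a non-constant map, then $h$ is dynamical.*

*Proof.* In each $D_i$ choose six disjoint, relatively compact open sets meeting $J_g$. By (A), two of them receive inverse branches defined on the same domain $D_{j(i)}$. The set $U$ also receives a branch defined on some $D_i$.

Follow $i\mapsto j(i)$ until a cycle is reached, and compose. We obtain a domain $D$, a branch $\gamma_0:D\to U$, and branches $\gamma_1,\gamma_2:D\to D$ with disjoint, relatively compact images. After taking powers, $\gamma_1$ and $\gamma_2$ are branches of the same iterate.

Choose a sequence $\omega\in\{1,2\}^{\mathbb N}$ that is not eventually periodic, and put $\Gamma_k=\gamma_0\gamma_{\omega_1}\cdots\gamma_{\omega_k}$. The sets $\Gamma_k(D)$ shrink to a point $p\in J_g$ that is not preperiodic. The points $p_k=\Gamma_k^{-1}(p)$ stay in a compact subset of $D$.

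Put $r_k=\varepsilon|\Gamma_k'(p_k)|$ with $\varepsilon$ small. By Koebe's theorem, $u_k(\zeta)=\Gamma_k^{-1}(p+r_k\zeta)$ maps the unit disc into a fixed compact subset of $D$, and $|u_k'(0)|=\varepsilon$. Lemma 3.3 applies along a subsequence, with $v_k=f^{m_k}h\Gamma_k u_k$. ∎

**Proposition 3.6.** *If $g$ has an infinitely connected Fatou component, then $h$ is dynamical.*

*Proof.* Exhaust the component by smoothly bounded domains. This gives five Jordan domains as in Lemma 3.5 whose boundaries lie in the Fatou set. Choose a domain $D'\Subset D$ containing the compact set $J_g\cap D$. For a small $\varepsilon>0$, let $m_k$ be the first time at which $f^mh\Gamma_k(D')$ has diameter at least $\varepsilon$.

The maps $f^{m_k}h\Gamma_k$ are normal on $D'$, because their images there are small. They are normal on $D\setminus J_g$, because there they omit $J_f$. So they are normal on $D$. Their limits are non-constant by the choice of $m_k$. ∎

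## 4. The boundary of a Fatou component

In §§4–6 we take $g=f$ and write $J=J_f$. We assume that every periodic Fatou component of $f$ is fixed, and is simply connected or a Herman ring. Put $r(w)=\operatorname{dist}(w,J)$, and write $z=x+iy$.

For each fixed component $\Omega$, choose a conformal map $\Phi$ onto $\Omega$ from the unit disc or from an annulus $\{R<|\zeta|<1\}$. For a Herman ring use $\Phi(R/\zeta)$ as well. The maps
$$\varphi(z)=\Phi(e^{2\pi iz}),\qquad z\in S=\{0<y<y_0\},$$
are the *sides* of $f$. There are finitely many sides, and there is at least one. We take $y_0$ small, so that the collars $\varphi(S)$ are disjoint and close to $J$. The collars contain all points of the fixed components that are sufficiently close to $J$.

For $c\in J$ put
$$\lambda_c(z)=\frac{y\,|\varphi'(z)|}{|\varphi(z)-c|}.$$
The theorems of Koebe and Schwarz give $r(\varphi(z))\asymp y|\varphi'(z)|$ and $|\varphi''/\varphi'|\le C/y$. It follows that
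$$|\nabla\log\lambda_c|\le C/y,\qquad|\nabla\log(r\circ\varphi)|\le C/y,\qquad y^C/C\le r\circ\varphi\le C\lambda_c. \tag{4.1}$$

**Lemma 4.1.** *There is $\kappa\in(0,1/2)$ such that, for all $c\in J$ and small $y$,*
$$\int_0^1\lambda_c(x+iy)^2\,dx\le Cy\log\frac1y,\qquad\int_0^1\lambda_c(x+iy)\,dx\le Cy^{1/2+\kappa}.$$

The gain $\kappa>0$ comes from the method of Clunie and Pommerenke [CP]. It is essential in §6.

*Proof.* Put $v=\varphi'/(\varphi-c)$ and $M_p(y)=\int_0^1|v(x+iy)|^pdx$. By (4.1), $\varphi$ maps $[0,1)\times[y,2y]$ injectively into the annulus $y^C/C\le|w-c|\le C$. So the integral of $|v|^2$ over this rectangle is at most $C\log(1/y)$. By (4.1) again, $M_2(y)\le Cy^{-1}\log(1/y)$. This is the first estimate.

The function $v$ is holomorphic, zero-free and $1$-periodic, and $|v'/v|\le K/y$ for a constant $K$. Since $\Delta|v|^p=p^2|v|^p|v'/v|^2$, we have $M_p''\le p^2K^2M_p/y^2$. Comparison with the power solutions of the corresponding equation gives $M_p(y)\le C_p\,y^{-p^2K^2}$. For $0<p<1$, Hölder's inequality gives
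$$M_1\le M_p^{\frac1{2-p}}M_2^{\frac{1-p}{2-p}}\le C\,y^{-\frac{p^2K^2+1-p}{2-p}}\log\frac1y .$$
If $p<1/(2K^2)$, then $(p^2K^2+1-p)/(2-p)<1/2$. Multiplying by $y$ gives the second estimate. ∎

For $E\subset\mathbb R$, let $\mathcal H(E)$ be the infimum of $\sum|Q|^{1/2}$ over countable covers of $E$ by intervals $Q$. Define the open sets
$$E_c(t)=\{x:\lambda_c(x+iy)>y^{1/5}\text{ for some }y\le t\}.$$
Suppose $x\notin E_c(t)$. Then $\log(\varphi-c)$ has a finite limit along the vertical ray to $x$. So the vertical limit $\varphi(x)$ exists and lies in $J\setminus\{c\}$. Moreover, in any fixed cone at $x$,
$$|\varphi(z)-\varphi(x)|\le Cy^{1/5}. \tag{4.2}$$

Fix $c_0\in J$. Given $x_0\in\mathbb R$, put $I_t=[x_0-t,x_0+t]$. Call $x_0$ *regular* for the side if there is $t_0>0$ such that $x_0\notin E_{c_0}(t_0)$ and, for all small $t$, the compact set $A_t=I_t\setminus E_{c_0}(t_0)$ satisfies
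$$\mathcal H(I_t\setminus A_t)\le2t. \tag{4.3}$$
In that case $A_t$ has positive Lebesgue measure.

**Lemma 4.2.** *For each $c\in J$ we have $\mathcal H(E_c(t)\cap[0,1])\to0$ as $t\to0$. Consequently, the set of $x$ for which $\varphi(x)$ lies in a given countable set is $\mathcal H$-null. Almost every $x_0$ is regular.*

*Proof.* Call a dyadic interval $Q$ *bad* if $\lambda_c(x+iy)>y^{1/5}$ for some $x\in Q$ and $y\in[|Q|,2|Q|]$. By (4.1) and Lemma 4.1, the interval $[0,1]$ contains at most $Cs^{-2/5}\log(1/s)$ bad intervals of length $s$. So $\sum|Q|^{1/2}$, taken over these intervals, converges. The bad intervals of length at most $t$ cover $E_c(t)$, which proves the first assertion. The second follows because $\{x:\varphi(x)=c\}\subset\bigcap_tE_c(t)$.

Now take $c=c_0$, and place a mass $|Q|^{1/2}$ at the centre of each bad interval. This measure is locally finite and singular. So for almost every $x_0$, it gives $I_s$ mass at most $s$ for all small $s$. A short bad interval meeting $I_t$ then satisfies $|Q|^{1/2}\le t+|Q|$, hence $|Q|\le4t^2$. It follows that no short bad interval contains $x_0$, and that those meeting $I_t$ lie in $I_{2t}$. This gives (4.3). ∎

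Let $x_0$ be regular for $\varphi$. Put
$$C_x=\{z:|\operatorname{Re}z-x|<4\operatorname{Im}z<4t\},\qquad W_t=\bigcup_{x\in A_t}C_x .$$
Then $W_t$ is a Jordan domain with rectifiable boundary. By (4.2), $r(\varphi(z))\le Cy^{1/5}$ on $W_t$, and $\varphi(W_t)\subset B(\varphi(x_0),Ct^{1/5})$.

Let $\sigma$ be a univalent symmetry of $J$ defined near $\varphi(x_0)$. We say that $\sigma$ *carries $\varphi$ to the side $\psi$ at $x_0$* if $\sigma\varphi(x_0+iy)\in\psi(S)$ for all small $y$. When $\psi=\varphi$ we say that $\sigma$ *preserves the side at $x_0$*.

For small $t$, the set $\sigma\varphi(W_t)$ is connected, avoids $J$ and is close to $J$. So it lies in $\psi(S)$. Hence there is a holomorphic lift $\tilde\sigma:W_t\to S$ with $\psi\tilde\sigma=\sigma\varphi$.

The set $A_t$ may be a Cantor set, so Schwarz reflection is unavailable. The following lemma replaces it.

**Lemma 4.3.** *There is $\theta>0$ such that, for small $t$, the functions $\tilde\sigma,\tilde\sigma'$ extend continuously to $W_t\cup A_t$, with $\tilde\sigma$ real and $\tilde\sigma'>0$ on $A_t$. Uniformly for $x\in A_t$ and $z\in C_x\cup A_t$,*
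$$\tilde\sigma'(z)=\tilde\sigma'(x)+O(|z-x|^\theta),\qquad\tilde\sigma(z)=\tilde\sigma(x)+\tilde\sigma'(x)(z-x)+O(|z-x|^{1+\theta}). \tag{4.4}$$

*Proof.* Let $z\in W_t$. Both $\varphi(z)$ and $\psi(\tilde\sigma(z))$ lie within $Cy^{1/5}$ of $J$. Consider the hyperbolic discs of radius $R=2\theta\log(1/y)$ about $z$ and $\tilde\sigma(z)$ in the upper half-plane. If $\theta\in(0,1/2)$ and $t$ are small enough, (4.1) shows that these discs lie in $S$ and that their images under $\varphi$ and $\psi$ have diameter $O(y^{1/10})$. So the germ of $\tilde\sigma$ at $z$ and its inverse continue to these discs, with values in the half-plane.

In unit disc coordinates centred at $z$ and $\tilde\sigma(z)$, the germ becomes a map $\chi:B(0,s)\to B(0,1)$ with $\chi(0)=0$. Here $s=\tanh(R/2)\ge1-2y^{2\theta}$. Schwarz's lemma, applied to $\chi$ and its inverse, gives $s\le|\chi'(0)|\le1/s$. Write $\chi(s\zeta)=\sum a_k\zeta^k$. Then $\sum|a_k|^2\le1$ and $|a_1|\ge s^2$, so $a_2,a_3=O(y^\theta)$. With $\mathcal S$ denoting the Schwarzian derivative, we obtain
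$$|\mathcal S\tilde\sigma(z)|\le Cy^{\theta-2},\qquad\frac{y|\tilde\sigma'(z)|}{\operatorname{Im}\tilde\sigma(z)}=1+O(y^{2\theta}). \tag{4.5}$$

Choose a Möbius map $M$ such that $u=M\tilde\sigma$ has $u'=1$ and $u''=0$ at $z_*=x_0+it/2$. The function $N=u''/u'$ satisfies $N'=\mathcal S\tilde\sigma+N^2/2$. Every point of $W_t$ is reached from $z_*$ by a path of length $O(t)$ at heights at least $t/2$, followed by a vertical descent.

Suppose $|N|\le Ky^{\theta-1}$ along an initial part of such a path. Integrating the equation gives $|N|\le C(1+K^2t^\theta)y^{\theta-1}$ there. For $K=2C$ and small $t$, this strictly improves the assumed bound. Hence $|N|\le Ky^{\theta-1}$ throughout $W_t$. It follows that $u'=1+O(t^\theta)$, and that $u$ and $u'$ have limits at $x_0$.

If $M^{-1}$ had its pole at $u(x_0)$, then $\tilde\sigma(z)\sim c/(z-x_0)$ in $C_{x_0}$ for some $c\ne0$. This is impossible, since $\operatorname{Im}\tilde\sigma$ is bounded. So, after decreasing $t$, we have $|\tilde\sigma'|\asymp1$ and $|\tilde\sigma''|\le Cy^{\theta-1}$ on $W_t$.

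Integration gives (4.4) in each cone. For two points $x,x'\in A_t$, pass through the point $x+i|x-x'|/3\in C_x\cap C_{x'}$. The value $\tilde\sigma(x)$ is real because $\sigma\varphi(x+iy)$ tends to $J$. Letting $y\to0$ in the second relation of (4.5) gives $|\tilde\sigma'(x)|=\operatorname{Re}\tilde\sigma'(x)$, so $\tilde\sigma'(x)>0$. ∎

We will use the following consequences for small $t$.

- The map $\tilde\sigma$ is increasing and bi-Lipschitz on $A_t$. So for almost every $x\in A_t$, both $x$ and $\tilde\sigma(x)$ are regular. We may replace $x_0$ by any such $x$.
- By Rouché's theorem, $\tilde\sigma(C_x)$ contains all points of the cone $|\operatorname{Re}z-\tilde\sigma(x)|<2\operatorname{Im}z$ near its vertex, uniformly in $x\in A_t$.
- Hence $\psi(\tilde\sigma(x))=\sigma\varphi(x)$, and (4.2) holds for $\psi$ in this cone. If $\tilde\sigma(x)$ is regular, then $\sigma^{-1}$ carries $\psi$ to $\varphi$ there.

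The next two sections prove the main technical result.

**Proposition 4.4.** *A univalent symmetry $\sigma$ of $J$ that preserves a side at a regular point $x_0$ is dynamical.*

## 5. Attracting and parabolic basins

Suppose the side belongs to a basin. Then $\beta=\Phi^{-1}f\Phi$ is a finite Blaschke product of degree at least $2$. Call $x\in\mathbb R$ *expanding* if the inverse branches of $\beta^n$ sending $\beta^n(e^{2\pi ix})$ to $e^{2\pi ix}$ are defined on discs of a fixed radius and contract exponentially in $n$.

An expanding point $x$ satisfying (4.2) gives a fast point $\varphi(x)$. Indeed, pull back the point lying radially inside $\beta^n(e^{2\pi ix})$ at a small fixed distance. By Koebe's theorem we obtain a point $z_n$ in a narrow cone at $x$, exponentially close to $x$. So $\varphi(z_n)$ is exponentially close to $\varphi(x)$. Meanwhile $f^n\varphi(z_n)$ stays in a compact subset of the basin, and $f^n\varphi(x)\in J$.

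By Lemma 3.4, it therefore suffices to find $x\in A_t$ such that $x$ and $\tilde\sigma(x)$ are expanding and $\varphi(x)$ is not preperiodic. In an attracting basin every point is expanding, and Lemma 4.2 finishes the proof.

Suppose the basin is parabolic. Use an upper half-plane coordinate $u$ with the Denjoy–Wolff point at $\infty$. Then
$$\beta(u)=b_1u+b_0-\sum_i\frac{c_i}{u-p_i},\qquad b_1\ge1,\quad b_0,p_i\in\mathbb R,\quad c_i>0 .$$
An attracting petal shows that the hyperbolic distance between consecutive points of an orbit tends to $0$. This excludes $b_1>1$. It then excludes $b_0\ne0$, for which orbits escape linearly with bounded imaginary part. So $b_1=1$ and $b_0=0$.

We have $\beta'>1$ on $\mathbb R$ and $|\operatorname{Im}\beta(u)|\ge|\operatorname{Im}u|$. Hence the postcritical set avoids a strip around $\mathbb R$, and all inverse branches of all iterates are univalent on this strip.

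A *prepole* of order $n\geq 0$ is a point $q$ with $\beta^n(q)=p_i$ for some $i$. Its *size* is $s(q)=1/(\beta^n)'(q)\le1$. The pull-back to $q$ of a small fixed interval about $p_i$ contains no other prepole of order at most $n$. By Koebe's theorem, distinct prepoles therefore satisfy
$$|q-q'|\ge\varepsilon\min(s(q),s(q')) \tag{5.1}$$
for a fixed $\varepsilon>0$.

Suppose $u\in\mathbb R$ satisfies $\inf_q|u-q|/s(q)>0$. By Koebe's theorem its orbit stays away from the poles. Since $|\beta(u)|<|u|$ for large real $u$, the orbit is bounded. So $\beta'$ is bounded away from $1$ along the orbit, and $u$ is expanding.

We now use the usual construction of badly approximable numbers. After moving $x_0$, neither $x_0$ nor $\tilde\sigma(x_0)$ corresponds to $u=\infty$. For small $t$, the maps $x\mapsto u(x)$ and $x\mapsto u(\tilde\sigma(x))$ on $A_t$ extend to bi-Lipschitz homeomorphisms of $\mathbb R$. Pull back the prepoles by these two maps, keeping their sizes. We get two families of points, each satisfying (5.1) with a smaller $\varepsilon$.

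Put $\ell_n=100^{-n}|I_t|$. The *level* of $q$ is the least $n\ge0$ with $\varepsilon s(q)>3\ell_n$. Starting from $I_t$, divide each retained interval $Q$ of length $\ell_n$ into $100$ equal parts. The tripled interval $3Q$ contains at most one point of level $n$ from each family. So we can retain $90$ parts that are at distance at least $\ell_{n+1}$ from all points of level $n$.

Every point $x$ of the resulting Cantor set satisfies $\inf_q|x-q|/s(q)>0$ for both families. The uniform probability measure $\nu$ on this set satisfies $\nu(Q)\le30(|Q|/|I_t|)^{1/2}$ for every interval $Q$. By (4.3), $\nu(A_t)>0$ for small $t$. By Lemma 4.2, the set where $\varphi(x)$ is preperiodic is $\nu$-null. So the required $x$ exists, and Proposition 4.4 holds for basins.

## 6. Rotation domains

Now suppose that $f\varphi(z)=\varphi(z+\alpha)$ with $\alpha$ irrational. Put $\Lambda=\mathbb Z+\alpha\mathbb Z$.

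**Lemma 6.1.** *Suppose $\tilde\sigma(z)=az+b$ with $a>0$ and $b$ real. Suppose there are $s_k\to0$ and integers $n_k,m_k\ge1$ such that $s_k\equiv n_k\alpha$ and $as_k\equiv m_k\alpha$ modulo $1$. Then $\sigma$ is dynamical and $a=1$.*

*Proof.* On a thin strip, the map $z\mapsto(\varphi(z),\varphi(az+b))$ lifts to a map $\xi$ into the component $X$ containing the graph of $\sigma$. We have
$$G_{n_k,m_k}(\xi(z))=\xi(z+s_k)\longrightarrow\xi(z).$$
Also $s_k\neq0$, $n_k\to\infty$, and $\varphi(z)$ is not periodic. By Lemma 3.2, $X$ is compact and dynamical. The degree identity of Lemma 3.1 gives $n_k=m_k$. Thus $(a-1)s_k$ is an integer tending to $0$, and $a=1$. ∎

In particular, $\sigma$ is dynamical if $\tilde\sigma$ is a translation. **For the rest of this section we assume that $\tilde\sigma$ is not a translation, and we derive a contradiction.**

### A strong contraction

By the Luzin–Privalov uniqueness theorem, $\tilde\sigma'\ne1$ almost everywhere on $A_t$. After moving $x_0$, and inverting $\sigma$ if necessary, we have $\tilde\sigma'(x_0)<1$.

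Side-preserving symmetries $\sigma_1,\sigma_2$, with sets $A_t^1,A_t^2$, can always be composed. By ergodicity of the rotation, there is $j\ge0$ such that $\tilde\sigma_1(x)+j\alpha\in A^2_t+\mathbb Z$ for a set of $x\in A^1_t$ of positive measure. By Lemma 4.2, almost every such $x$ is regular, and $f^j$ is locally injective at $\sigma_1\varphi(x)$. Then $\sigma_2f^j\sigma_1$ preserves the side at $x$, and its lift is
$$z\mapsto\tilde\sigma_2(\tilde\sigma_1(z)+j\alpha+k),\qquad k\in\mathbb Z. \tag{6.1}$$

Repeating this, we obtain a symmetry $\tau$ preserving the side at a regular point, again called $x_0$, for which $a=\tilde\tau'(x_0)$ is as small as we wish. With $\kappa$ from Lemma 4.1, put
$$\delta=1-\kappa/4,\qquad q=a/2,\qquad L=\lfloor1/(4a)\rfloor,\qquad M=L/2 .$$
We take $a<1/10$ so small that $M\ge q^{-\delta}$. From now on $I_t$, $A_t$ and $W_t$ refer to $\tau$.

### Distortion control

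Call a symmetry $F$ *tame* at a Fatou point $w$ if it is defined on $B(w,100\,r(w))$ and satisfies $|F'/F'(w)-1|\le1/100$ there. This disc meets $J$, and $F$ is injective on it. Since $F$ is a symmetry, $r(F(w))$ lies between $0.99$ and $1.01$ times $|F'(w)|r(w)$. So, in the units $r(w)$ and $r(F(w))$, both $F$ and its inverse stretch distances by a factor at most $1.03$.

**Lemma 6.2.** *Fix finitely many symmetries $F_i$ of $J$, and a compact set $K_i$ in the domain of each. There are a finite set $\mathcal C\subset J$ and $\varepsilon>0$ such that, with $\lambda=\sum_{c\in\mathcal C}\lambda_c$, the following holds. If*
$$w_k=\varphi(z_k)\in K_{i_k},\qquad w_{k+1}=F_{i_k}(w_k)\quad(0\le k<n),\qquad\sum_{k<n}\lambda(z_k)\le\varepsilon,$$
*then $F_{i_{n-1}}\circ\dots\circ F_{i_0}$ is tame at $w_0$.*

*Proof.* Let $\mathcal C$ consist of $c_0$ and the critical points of each $F_i$ that lie in $J$ and in a fixed compact neighbourhood of $K_i$. At points close to both $J$ and $K_i$ we have $|F_i''/F_i'|(w)\le C\sum_{c\in\mathcal C}|w-c|^{-1}$. By (4.1), the $w_k$ are close to $J$ when $\varepsilon$ is small.

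If the first $k$ maps have a tame composition, the image of $B(w_0,100\,r(w_0))$ lies in $B(w_k,103\,r(w_k))$. On this disc, $\log F_{i_k}'$ varies by at most $C\lambda(z_k)$. These variations sum to at most $C\varepsilon$, so the claim follows by induction. ∎

The next lemma shows that, at many places, the small-scale picture of $J$ is a copy of a picture at a fixed scale. This will allow us to use (L) uniformly.

**Lemma 6.3.** *For some small $t$ there are a compact set $Y\subset\varphi(S)$ and a sequence of scales $\rho\to0$ with the following property. For each $\rho$ there is a $\rho$-separated set $Z_\rho\subset A_t$ with at least $\rho^{-\delta}/C$ points. For every $x\in Z_\rho$, some symmetry $\Theta$ is tame at a point $w\in Y$ and satisfies $\Theta(w)=\varphi(x+i\rho)$.*

*Proof.* Write $I=I_t$. For small $t$, (4.4) shows that $\tilde\tau|_{A_t}$ extends to a map $T:I\to\mathbb R$ with difference quotients in $[a/2,2a]$. The numbers $j\alpha+k$ with $j\ge0$ and $k\in\mathbb Z$ are dense. So there are $L$ maps $T_i=T+j_i\alpha+k_i$ sending $I$ to subintervals of $I$ at mutual distances at least $a|I|$. The intervals $T_{\omega_1}\cdots T_{\omega_n}(I)$, called cylinders of level $n$, are then at mutual distances at least $q^n|I|$.

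Apply Lemma 6.2 to the maps $F_i=f^{j_i}\tau$ on $\overline{\varphi(W_t)}$. By (4.3) and Lemma 4.2, for small $y_1$ the set
$$A'=A_t\setminus\bigcup_{c\in\mathcal C}E_c(y_1)$$
satisfies $\mathcal H(I\setminus A')<3t$. Cover $I\setminus A'$ by non-degenerate intervals $Q$ with $\sum|Q|^{1/2}\le3t$.

Let $n(Q)$ be the largest $n$ with $q^n|I|>|Q|$. Then $Q$ meets at most one cylinder of level $n(Q)$. If it meets one, declare the word of that cylinder *forbidden*. Since $M\ge q^{-1/2}$, for small $t$ we have
$$\sum_QM^{-n(Q)}\le q^{-1/2}\sum_Q(|Q|/|I|)^{1/2}\le\tfrac12 .$$

We use a standard counting argument; compare [Mi]. Let $N_n$ be the number of words of length $n$ with no forbidden subword. We claim that $N_{n+1}\ge MN_n$. Appending a letter to such a word can only create a forbidden suffix. So, by induction,
$$N_{n+1}\ge LN_n-\sum_{n(Q)\le n+1}N_{n+1-n(Q)}\ge\Big(2M-\sum_QM^{1-n(Q)}\Big)N_n\ge MN_n .$$
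Let $N_{n,l}$ count those words of length $n$ that can be extended by $l$ letters without a forbidden subword. Then $N_{kn+l}\le N_{n,l}^kL^l$ for all $k$, so $N_{n,l}\ge M^n$. Letting $l\to\infty$, at least $M^n$ words of length $n$ begin an infinite word $\omega$ with no forbidden subword.

Put $\rho=q^n|I|$. Choose one such $\omega$ for each of these prefixes, and let $Z_\rho$ be the set of points they code. It is $\rho$-separated and has at least $q^{-n\delta}$ points.

Fix $\omega$, and let $x^{(k)}$ be the point coded by its $k$-th shift. Then $T_{\omega_k}(x^{(k)})=x^{(k-1)}$. Since $\omega$ has no forbidden subword, every $x^{(k)}$ lies in $A'$.

Start from $z^{(0)}=x^{(0)}+i\rho$. By (4.4) and Rouché's theorem, we can successively solve $\tilde\tau(z^{(k)})+j_{\omega_k}\alpha+k_{\omega_k}=z^{(k-1)}$ with
$$z^{(k)}-x^{(k)}=\frac{z^{(k-1)}-x^{(k-1)}}{\tilde\tau'(x^{(k)})}\Big(1+O\big(|z^{(k-1)}-x^{(k-1)}|^\theta\big)\Big).$$
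Continue as long as $|z^{(k)}-x^{(k)}|\le y_*$, where $y_*<y_1$ is a small constant. These distances grow by factors between $2$ and $4/a$. So the angular errors sum to $O(y_*^\theta)$, and each $z^{(k)}$ stays in a narrow cone at $x^{(k)}$, as the construction requires.

Since $x^{(k)}\in A'$, we have $\sum_k\lambda(z^{(k)})\le Cy_*^{1/5}\le\varepsilon$. Let $m$ be the last index. By Lemma 6.2, $\Theta=F_{\omega_1}\circ\dots\circ F_{\omega_m}$ is tame at $w=\varphi(z^{(m)})$, and it sends $w$ to $\varphi(z^{(0)})$. The height of $z^{(m)}$ lies in $[ay_*/8,\,y_*]$, so $w$ lies in a fixed compact set. ∎

### The counting argument

**Lemma 6.4.** *The lift $\tilde\tau$ is affine, and $\Lambda\cap a^{-1}\Lambda$ is not discrete.*

*Proof.* Apply Lemma 6.2 to $f$ and $\tau$, and let $\lambda$ now denote the resulting function. Let $\rho\to0$ through the scales of Lemma 6.3. For $x\in Z_\rho$ write $z=x+i\rho$.

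The points $z$ have height $\rho$ and are $\rho$-separated. By (4.4), the same holds for the points $\tilde\tau(z)$, up to constant factors. So (4.1) and Lemma 4.1 give, for every real $s$,
$$\sum_{x\in Z_\rho}\big(\lambda(z+s)+\lambda(\tilde\tau(z)+s)\big)\le C\rho^{\kappa-1/2}.$$
Put $P=\lfloor\rho^{-(1+\kappa)/2}\rfloor$. The average over $Z_\rho$ of
$$\sum_{j=0}^P\big(\lambda(z+j\alpha)+\lambda(\tilde\tau(z)+j\alpha)\big)$$
is at most $C\rho^{\delta}P\rho^{\kappa-1/2}\le C\rho^{\kappa/4}$. Thus, for at least half of the points $x\in Z_\rho$, all the maps $f^j$ and $f^j\tau$ with $0\le j\le P$ are tame at $\varphi(z)$.

Consider the triples $(x,j,l)$ with $x$ such a point and $0\le j,l\le P$. There are at least $\rho^{-2-3\kappa/4}/C$ of them. Put $\eta=\rho^{\kappa/5}$. For each triple, record

- $x$, to precision $\eta$;
- $x+j\alpha$ modulo $1$, to precision $\eta\rho$;
- $\tilde\tau(x)+l\alpha$ modulo $1$, to precision $\eta\rho$.

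There are only $O(\rho^{-2-3\kappa/5})$ possible records. So two distinct triples $(x_1,j_1,l_1)$ and $(x_2,j_2,l_2)$ have the same record. Hence there are $s\equiv(j_1-j_2)\alpha$ and $s'\equiv(l_1-l_2)\alpha$ modulo $1$ with
$$s=o(1),\qquad x_2=x_1+s+o(\rho),\qquad\tilde\tau(x_2)=\tilde\tau(x_1)+s'+o(\rho).$$
Put $z_i=x_i+i\rho$ for $i=1,2$. By (4.4) we have $\tilde\tau'(x_2)=\tilde\tau'(x_1)+o(1)$, and therefore
$$\tilde\tau(u+s)=\tilde\tau(u)+s'+o(\rho)\qquad\text{for }|u-z_1|<\rho/2. \tag{6.2}$$

We show that this relation is exact. Take $\Theta$ and $w$ from Lemma 6.3 for the point $x_1$, and put
$$H=\Theta^{-1}\circ(f^{l_1}\tau)^{-1}\circ(f^{l_2}\tau)\circ(f^{j_2})^{-1}\circ f^{j_1}\circ\Theta .$$
Here $f^{j_1},f^{l_1}\tau$ are the tame maps at $\varphi(z_1)$, and $f^{j_2},f^{l_2}\tau$ are the tame maps at $\varphi(z_2)$. The base points of consecutive factors agree up to $o(1)$ times their distance to $J$. So $H$ is a symmetry from $B(w,3r(w))$ into $B(w,4r(w))$.

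On a disc about $z_1$ whose radius is a small fixed multiple of $\rho$, the map $(f^{j_2})^{-1}f^{j_1}$ sends $\varphi(u)$ to $\varphi(u+s)$. By (6.2), it follows that $H-\mathrm{id}\to0$ on a disc of fixed radius about $w$.

Pass to a subsequence with $w\to w_\infty\in Y$. By Vitali's theorem, $H\to\mathrm{id}$ on $B(w_\infty,2r(w_\infty))$, and this disc meets $J$. By (L), $H=\mathrm{id}$ for small $\rho$. Consequently
$$\tilde\tau(u+s)=\tilde\tau(u)+s'\qquad\text{near }z_1. \tag{6.3}$$

We have $s\ne0$. Otherwise $j_1=j_2$, and $x_1=x_2$ by separation. Then (6.3) gives $s'=0$, so $l_1=l_2$ and the triples coincide.

The identity (6.3) continues analytically along the segment $u=x_1+iy$, $\rho\le y<t$, because there $u\in C_{x_1}$ and $u+s\in C_{x_2}$. So $\tilde\tau'(u+s)=\tilde\tau'(u)$ on this segment. Take a subsequence along which $x_1$ converges, divide the difference by $s$, and let $\rho\to0$. We find that $\tilde\tau''$ vanishes on a vertical segment in $W_t$.

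So $\tilde\tau$ is affine, with slope $a$. By (6.3), $as=s'$. The numbers $s$ are therefore non-zero elements of $\Lambda\cap a^{-1}\Lambda$ tending to $0$. ∎

### The contradiction

By Lemma 6.4, the group $\Lambda\cap a^{-1}\Lambda$ has rank $2$. So multiplication by $a$ is an automorphism of the $\mathbb Q$-vector space $\mathbb Q\alpha+\mathbb Q$. Let $R$ be its matrix in the basis $(\alpha,1)$. The real linear form $e(n,k)=n\alpha+k$ satisfies $e\circ R=a\,e$. So its kernel $\mathbb R(1,-\alpha)$ is an eigenline of $R$, with a real eigenvalue $a'\ne0$.

The group $\Lambda\cap a^{-2}\Lambda$ has finite index in $\Lambda$, so it is dense. Choose elements $s_i=n_i\alpha+k_i\to0$ in it with $n_i\ge1$, and write $a^2s_i=m_i\alpha+k_i'$. Since $(n_i,k_i)/n_i\to(1,-\alpha)$, we have $m_i/n_i\to(a')^2>0$. Hence $m_i\ge1$ for large $i$.

By (6.1), some side-preserving symmetry $\tau f^j\tau$ has an affine lift of slope $a^2$. Lemma 6.1 applies to it and gives $a^2=1$. This contradicts $a<1/10$.

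So $\tilde\sigma$ is a translation and $\sigma$ is dynamical. This completes the proof of Proposition 4.4. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** By Lemma 3.1, parts 1 and 2 follow once $h$ is shown to be dynamical. After restriction, $h$ is univalent. If $f$ has an infinitely connected Fatou component, apply Proposition 3.6 to $h^{-1}$. Otherwise, replace $f$ by an iterate so that the assumptions of §4 hold. Let $N$ be the number of sides of $f$.

Apply Lemma 3.5 to any five suitable discs. Put $h_k=h\Gamma_k:D\to\hat{\mathbb C}$ and $\nu_k=h_k^*\mu_f$. We claim that *among any $N+1$ of the measures $\nu_k$, two are proportional.*

Choose $m$ with $f^mh_0(D)\supset J_f$. Let $E\subset D$ be the countable set of points at which some $f^nh_k$ is critical. By Lemma 4.2, there are a side $\varphi$ and a regular point $x_0$ with $\varphi(x_0)\notin f^mh_0(E)$. Let $\gamma$ be a local inverse of $f^mh_0$ at $\varphi(x_0)$.

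For each of the $N+1$ indices $k$, the curve $h_k\gamma\varphi(x_0+iy)$, with $y$ small, lies in one Fatou component and tends to $J_f$. By Sullivan's theorem, some $f^{n_k}$ maps it into a fixed component. So $\sigma_k=f^{n_k}h_k\gamma$ is univalent near $\varphi(x_0)$ and carries $\varphi$ to some side $\psi_k$ at $x_0$. By Lemma 4.3 we may move $x_0$ so that all the points $\tilde\sigma_k(x_0)$ are regular.

Two distinct indices $k,l$ have $\psi_k=\psi_l$. Then $\sigma_l\sigma_k^{-1}$ preserves this side at $\tilde\sigma_k(x_0)$, so it is dynamical by Proposition 4.4. Its graph is the image under $(f^{n_k},f^{n_l})$ of a piece of the graph of $h_lh_k^{-1}$. Hence $h_lh_k^{-1}$ is dynamical on the connected set $h_k(D)$. By Lemma 3.1, $\nu_l$ is proportional to $\nu_k$. This proves the claim.

So infinitely many $\nu_k$ are multiples of one probability measure $\nu$ on $D$. Their masses lie in $(0,1]$, because the $h_k$ are injective. Choose $m_k\ge0$ such that $(f^{m_k}h_k)^*\mu_f=c_k\nu$ with $1\le c_k\le\deg f$. By (N), a subsequence of $f^{m_k}h_k$ has a non-constant limit. By Lemma 3.5, $h$ is dynamical.

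For part 3, fix five discs $D_i$ with disjoint closures, each meeting $J_g$. Given $h$, (A) provides an inverse branch $\gamma:D_i\to U$ of some $g^n$ such that $h\gamma$ is injective. By part 2, $(h\gamma)^*\mu_f$ is a multiple of $\mu_g|_{D_i}$, and its mass is at most $1$. Choose $m\geq0$ such that $F=f^mh\gamma$ pulls $\mu_f$ back to a measure of mass in $[1,\deg f]$.

By (N) and (L), only finitely many such maps $F$ exist. Each has its graph in an algebraic curve, and $(g^n,f^m)$ maps the graph of $h$ into that curve. ∎

**Proof of Theorem B.** The implications (c)⇒(a)⇒(b) are clear. Under (b), the identity on a suitable disc is a symmetry from $J_g$ to $J_f$. By the proof of Theorem A, the diagonal is dynamical, and Lemma 3.1 gives (c).

The implication (c)⇒(d) is the theorem of Levin and Przytycki [LP], in the form stated in [Ye, §1]. It holds for maps that are not conjugate to a power, $\pm$Chebyshev or Lattès map, and all of those have smooth Julia sets. Conversely, $F\circ F=F\circ G$ gives $\deg F=\deg G$ and $G^*\mu_f=(\deg G)\mu_f$. Since $\mu_f$ has no atoms, it equals $\mu_g$. ∎

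**Proof of Corollary C.** Suppose such a map $h$ exists for $J_f$. Shrink its range to a round disc $V$ meeting the limit set, in which the limit set coincides with the image of $J_f$. Put $\nu=h_*\mu_f$ on $V$. The group contains a loxodromic element $\gamma$ with both fixed points in $V$.

The set $V\cap\gamma^{-1}V$ is an intersection of two round discs, so it is connected. Theorem A, applied to $h^{-1}\gamma h$, gives $\gamma^*\nu=c\,\nu$ on this set with a single constant $c$. The measure $\nu$ has no atoms, and both fixed points lie in its support. The attracting fixed point forces $c<1$, and the repelling one forces $c>1$. This is a contradiction. ∎
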